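\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathscr O}
\newcommand{\sT}{\mathscr T}
\newcommand{\HH}{\mathrm H}
\newcommand{\TT}{\mathrm T^1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Spec}{Spec}

\title{The Lipman--Zariski conjecture fails in codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

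\begin{abstract}
We construct a singular normal surface germ in $\C^5$ whose tangent sheaf is free.
This determines the exact range of codimensions in which the Lipman--Zariski conjecture is valid: it holds for subvarieties of codimension at most two in a smooth variety, and it fails in codimension three.
The germ is defined by Pfaffians, so the conjecture also fails for smoothable singularities.
As an application, we show that smooth surfaces in $\PP^5$ can degenerate to a singular surface with locally free tangent sheaf.
\end{abstract}

\maketitle

\section{Introduction}

Can the smoothness of a complex variety $X$ be read off from its tangent sheaf $\sT_X = \mathscr H\!om(\Omega^1_X, \sO_X)$?
The Lipman--Zariski conjecture predicted that it can: if $\sT_X$ is locally free, then $X$ should be smooth.
Such an $X$ is normal~\cite[Thm.~3]{Lip65}, and it is smooth as soon as it is smooth in codimension two~\cite[Corollary]{Fle88}.

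Apart from the graded case~\cite{Hoc77}, there are two main groups of positive results.
The first restricts the \emph{resolution} of $X$.
It covers log canonical singularities~\cite{Dru14, GK14} and surface singularities of low genus~\cite{Gra18, BG20}.
The second restricts the \emph{equations} of $X$.
It covers hypersurfaces~\cite{SS72} and, by a theorem of K\"allstr\"om, all local complete intersections~\cite[Cor.~1.3]{Kal11}.

A recent preprint of OpenAI~\cite{OAI26} gives a counterexample to the general conjecture.
It is obtained by regluing a neighbourhood of a negative curve and contracting the curve, a procedure that offers little control over equations or smoothings.
One is therefore led to ask how far K\"allstr\"om's theorem extends.
A normal surface singularity with free tangent sheaf is Gorenstein, so the first case beyond complete intersections is that of Gorenstein ideals of codimension three.
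These resemble complete intersections in many ways: they obey a structure theorem, their deformations are unobstructed, and in dimension two they are smoothable.
We show that the conjecture already fails for them.

\begin{thm}[A counterexample in $\C^5$] \label{main}
There is a singular normal surface germ $(X,0) \subset (\C^5,0)$ such that $\sT_X$ is free.
Its ideal is generated by the $6 \times 6$ Pfaffians of a skew-symmetric $7 \times 7$ matrix of polynomials vanishing at the origin.
\end{thm}

\subsection*{Corollaries}

Together with the results quoted above, Theorem~\ref{main} settles the conjecture in each codimension.

\begin{cor}[The optimal codimension] \label{codim}
The Lipman--Zariski conjecture holds for all subvarieties of codimension at most $c$ in smooth complex varieties if and only if $c \le 2$.
For $c = 3$ there are counterexamples of every dimension $\ge 2$.
In particular, the least embedding dimension of a counterexample is five.
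\end{cor}

Nor can the conjecture be rescued by restricting it to limits of smooth varieties.

\begin{cor}[Smoothable counterexamples] \label{smoothable}
There is a normal, arithmetically Gorenstein surface $\overline X \subset \PP^5$ with exactly one singular point, such that $\sT_{\overline X}$ is locally free and $\overline X$ is a flat limit of smooth surfaces in $\PP^5$.
\end{cor}

\begin{rem}
Gorenstein ideals of codimension three lie in the linkage class of a complete intersection~\cite{Wat73}.
So the conjecture fails for that class as well.
\end{rem}

\subsection*{Method of proof}

We start from a cone with Euler vector field $E$ and two functions $x_1, x_2$ of degree one that have common zeros outside the vertex.
We deform the cone so that $x_1 E$ and $x_2 E$ survive and become a basis of the tangent sheaf.
A pencil with simple base points, a determinant appearing at second order, and a residue condition at that order are also the mechanism of~\cite{OAI26}, which is the closest earlier work.
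We do not use any of its results.

There are two new ingredients.
Theorem~\ref{criterion} gives conditions under which the process can be carried out through \emph{flat} deformations of the coordinate ring, so that the format of the equations is preserved.
Proposition~\ref{cone} provides a Pfaffian cone satisfying these conditions.
The delicate condition is a numerical identity between two residue sums, and we meet it by building a free parameter into the matrix.

\section{Notation and basic facts}

The ground field is $\C$.

\subsection*{Pfaffians}

For a skew-symmetric $7 \times 7$ matrix $M$, let $\Pf(M)$ be the ideal of its $6 \times 6$ Pfaffians.
If $M$ is regarded as a $2$-form, this is the ideal of coefficients of $M \wedge M \wedge M$.
In the space of $2$-forms on $\C^7$, the forms of rank $\le 2$ have codimension $10$.
At a form $M$ of rank $4$, the Pfaffians define a smooth subscheme of codimension $3$, whose tangent space consists of the forms that restrict to zero on $\ker M$.

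\begin{fct}[\cite{BE77}, {\cite[\S 9]{Har10}}] \label{BE}
Let $M$ have entries in the maximal ideal of a regular local ring $\sO$.
Then $\Pf(M)$ has height at most three.
If equality holds, $\sO/\Pf(M)$ is Gorenstein, with free resolution
\[ 0 \longrightarrow \sO \longrightarrow \sO^7 \xrightarrow{\ M\ } \sO^7 \longrightarrow \sO. \]
In that case every skew-symmetric deformation of $M$ defines a flat deformation of $\sO/\Pf(M)$, and every first-order deformation arises in this way.
The same holds in the graded setting.
\end{fct}

\subsection*{Cones}

Let $C$ be a smooth projective curve and $L$ an ample line bundle with $\omega_C \cong L^a$, $a > 0$.
Put $R = \bigoplus_j \HH^0(C, L^j)$, and let $U$ be the complement of the vertex in $\Spec R$.
Local sections of $L^j$ are the same as functions of degree $j$ on the corresponding part of $U$.
All our objects will be homogeneous, so that we are dealing with coherent sheaves on $C$ and may use its classical topology.

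Let $E$ be the Euler field and $\omega$ a nowhere vanishing $2$-form of degree $-a$ on $U$.
Set $\lambda = \iota_E \omega$.
Locally over $C$ there are coordinates $w, z$ of degrees $1, 0$ with $E = w \partial_w$ and $\lambda = w^{-a} \dd z$.
Define a bracket by $\dd f \wedge \dd g = \{f,g\} \, \omega$, or equivalently by
\begin{equation} \label{bracket}
\{f,g\} \, \lambda = (Ef) \, \dd g - (Eg) \, \dd f.
\end{equation}
The vector field $X_f = \{f, \cdot\,\}$ satisfies $\lambda(X_f) = Ef$.

If a class $\psi \in \HH^1(C, L^a)$ is represented by a \v Cech cocycle $\mu^\beta - \mu^\alpha$ with $\mu^\alpha$ meromorphic, we put $\int \psi = \sum \Res(\mu^\alpha \lambda)$, the sum being over the points of $C$.
By Serre duality, this gives perfect pairings between $\HH^1(C, L^j)$ and $R_{a-j}$.

We will need the following computation twice.
Let $\tau^\alpha$ be local vector fields of degree $a$ with $\lambda(\tau^\alpha) = 1$.
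Then
\begin{equation} \label{chern}
\tau^\beta - \tau^\alpha = \psi_0^{\alpha\beta} E, \qquad \text{where} \quad \textstyle\int \psi_0 = \deg L.
\end{equation}
Indeed, for a nonzero rational section $f$ of $L$ we may take $\mu^\alpha = \tau^\alpha(f)/f$, and the residues of $\mu^\alpha \lambda$ are the orders of $f$.

\subsection*{Deformations}

Let $\TT = \bigoplus_j \TT_j$ be the module of first-order deformations of $R$.
It has finite length.
Since $R$ has depth two, \cite[Lemma~2]{Sch71} identifies it as
\[ \TT = \big\{ \eta \in \HH^1(U, \sT_U) \;\big|\; \eta(g) = 0 \text{ in } \HH^1(U, \sO_U) \text{ for all } g \in R \big\}. \]

\begin{lem}[Description of $\TT$] \label{T1}
The map $\lambda \colon \TT_j \to \HH^1(C, L^{j-a})$ is injective, and it is bijective for $j \ge a$.
Let $j < a$, and suppose that $H \in \HH^1(C, L^{j-a})$ satisfies $\int H \{g,g'\} = 0$ for all homogeneous $g, g' \in R$ with $\deg g + \deg g' = a - j$.
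Then $X_H/(j-a)$ lies in $\TT_j$ and maps to $H$.
\end{lem}

\begin{proof}
We use the exact sequence $0 \to \sO_U \cdot E \to \sT_U \xrightarrow{\lambda} \sO_U \to 0$.
An element of the kernel has the form $\psi E$, where $\psi \in \HH^1(C, L^j)$ is killed by all elements of $R$ of positive degree.
If $j \ne a$, duality gives $\psi = 0$.
If $j = a$, then $\psi E = 0$ by~\eqref{chern}.

For $j \ge a$, the conditions defining $\TT_j$ are vacuous, because $\HH^1(C, L^i) = 0$ for $i > a$.
This gives surjectivity.

For the last assertion, note that $\{Hg', g\} \lambda$ is a constant multiple of $\dd(Hgg')$ by~\eqref{bracket}, and so has no residues.
Hence $\int g' X_H(g) = \int H \{g,g'\} = 0$, and $X_H(g) = 0$ by duality.
\end{proof}

Fix $m > 0$ and a parameter $\eps$ of degree $-m$.
By $R^{(n)}$ we denote a graded flat deformation of $R$ over $\C[\eps]/(\eps^{n+1})$.
Derivations and forms are understood to be relative to the base.
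By depth, functions and vector fields on the deformed space $U$ are the same as elements and derivations of $R^{(n)}$.
Since $R$ is Gorenstein, $\omega$ lifts, compatibly in $n$, to homogeneous generators of the relative dualizing modules.
We denote these by $\omega$ again.
The extensions $R^{(n+1)}$ of a given $R^{(n)}$, if there are any, form a torsor under $\TT_{(n+1)m}$.

\begin{lem}[Obstructions to lifting derivations] \label{obs}
Let $n \ge 1$, let $R^{(n+1)}$ extend $R^{(n)}$, and let $\xi \in \TT_m$ be the class of the underlying first-order deformation.
Let $v$ be a derivation of $R^{(n)}$ of degree one that reduces to $xE$, where $x \in R_1$.
The obstruction $o(v)$ to lifting $v$ to $R^{(n+1)}$ lies in $\TT_{(n+1)m+1}$.
Moreover:
\begin{enumerate}
\item Changing $R^{(n+1)}$ by $\eta \in \TT_{(n+1)m}$ changes $o(v)$ by $\pm (n+1) m \, x \eta$.
\item Adding $\eps^n s E$ to $v$, where $s \in R_{nm+1}$, changes $o(v)$ by $\pm m s \xi$.
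\end{enumerate}
\end{lem}

\begin{proof}
If $v^\alpha$ are local lifts of $v$, then $o(v)$ is the class of $(v^\beta - v^\alpha)/\eps^{n+1}$.
For $g \in R^{(n+1)}$, the functions $v^\alpha(g)$ are local lifts of an element of $R^{(n)}$, and this element also lifts globally.
Hence $o(v) \in \TT$.
Up to sign, the two changes are
\[ [\eta, xE] = \eta(x) E - (n+1) m \, x \eta \quad \text{and} \quad [\xi, sE] = \xi(s) E - m s \xi. \]
The classes $\eta(x)$ and $\xi(s)$ are zero.
\end{proof}

\section{A criterion for deforming a cone}

We keep the above notation and make the following assumptions.
\begin{itemize}
\item We have $a = 2d - 2$ for an integer $d \ge 4$. We set $m = d - 2$, so that $a = 2m + 2$.
\item Every graded deformation $R^{(n)}$ has a graded extension $R^{(n+1)}$.
\item The space $R_1$ has a basis $x_1, x_2$, and the scheme $\Gamma = \{x_1 = x_2 = 0\} \subset C$ is reduced and nonempty.
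\end{itemize}
Let $H$ be a nowhere vanishing section of $L^{-d}(\Gamma)|_\Gamma$, that is, a principal part with a simple pole at every point of $\Gamma$.
We also write $H$ for its class in $\HH^1(C, L^{-d})$.
If $f$ vanishes along $\Gamma$, put $\dot f = (Hf)|_\Gamma$.
Consider the following two conditions.
\begin{itemize}
\item[(A)] $\int H \{g,g'\} = 0$ for all homogeneous $g, g' \in R$ with $\deg g + \deg g' = d$.
\item[(B)] The subspace $R_{j+d-1} \dot x_1 + R_{j+d-1} \dot x_2$ of $\HH^0(\Gamma, L^j|_\Gamma)$ is the whole space for $j > 0$. For $j = 0$, it is the space of functions on $\Gamma$ with sum zero.
\end{itemize}
By~(B) and duality, there are sections $b_i \in \HH^0(C, L^{d-1}(\Gamma))$ with $\Res(b_i \lambda) = \dot x_i$ along $\Gamma$.
The element $c = x_2 b_1 - x_1 b_2 \in R_d$ vanishes along $\Gamma$, and $\{x_1, x_2\}$ vanishes there to order at least two.
So we obtain two numbers
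\[ I_1 = \sum_\Gamma \dot c, \qquad I_2 = \sum_\Gamma H^2 \{x_1, x_2\}. \]
By~(B), $I_1$ does not depend on the choice of the $b_i$.
Our last condition is
\begin{itemize}
\item[(C)] $I_1 \ne 0$ and $\displaystyle \frac{I_2}{I_1} = \frac{m \, |\Gamma|}{d^2 \deg L} - \frac{2d-3}{d}$.
\end{itemize}

\begin{thm}[Lifting criterion] \label{criterion}
Assume {\rm (A)}, {\rm (B)} and {\rm (C)}.
Then for every $n \ge 2$ there are a graded deformation $R^{(n)}$ and derivations $v_1, v_2$ of $R^{(n)}$ of degree one such that
\[ v_i \equiv x_i E \pmod \eps, \qquad \omega(v_1, v_2) \equiv h \eps^2 \pmod{\eps^3}, \]
where $h = m^2 I_1 / (d^2 \deg L) \ne 0$.
\end{thm}

The proof occupies the rest of this section.
Write $\kappa = (2d-3)/d$.

\subsection*{Step 1: The first order}

By~(A) and Lemma~\ref{T1}, the class $\xi = -X_H/d$ lies in $\TT_m$.
Around each point of $\Gamma$ choose coordinates $w, z$ as above, with $z$ centred at that point.
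After rescaling them by constants we may assume $H = w^{-d}/z$.
Powers of $w$ are determined by homogeneity, and we omit them from local formulas.
Then
\[ \xi = \frac1z \, \partial_z - \frac1{d z^2} \, E, \qquad
   x_i = \dot x_i z + \ddot x_i z^2 + \cdots, \qquad
   b_i = \frac{\dot x_i}{z} + b_i^0 + \cdots, \]
where the last two formulas define $\ddot x_i$ and $b_i^0$.
At $z = 0$ we get
\begin{equation} \label{taylor}
H^2 \{x_1, x_2\} = \dot x_1 \ddot x_2 - \dot x_2 \ddot x_1, \qquad
\dot c = \dot x_2 b_1^0 - \dot x_1 b_2^0 + H^2 \{x_1, x_2\}.
\end{equation}

Glue the trivial deformations of $U$ over $C \setminus \Gamma$ and over small discs around $\Gamma$, by letting a function $f$ on the first chart correspond to $f - \eps \xi(f)$ over the discs.
As $\xi \in \TT_m$, the result comes from a deformation $R^{(1)}$.
Over $C \setminus \Gamma$ put
\[ \wt x_i = x_i + \eps \tfrac{d-1}{d} \, b_i, \qquad v_i = (x_i + \eps \kappa b_i) E. \]
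The principal part of $\xi(x_i)$ is $\frac{d-1}{d} \dot x_i / z$, so $\wt x_i \in R^{(1)}$.
Over a disc, $v_i$ becomes
\begin{equation} \label{local v}
(x_i + \eps \kappa b_i) E - \eps [\xi, x_i E] = (x_i + \eps \varphi_i) E + \eps m \frac{x_i}{z} \, \partial_z,
\end{equation}
where
\[ \varphi_i = \kappa b_i - \frac{\partial_z x_i}{z} - \frac{d-3}{d} \cdot \frac{x_i}{z^2} = \kappa b_i^0 - (\kappa + 1) \ddot x_i + O(z). \]
Thus $v_1$ and $v_2$ are derivations of $R^{(1)}$.
They satisfy $\wt x_2 v_1 - \wt x_1 v_2 = \eps \frac md c E$.

\subsection*{Step 2: The second order}

Choose any extension $R^{(2)}$.
Cover $C$ by small open sets so that each point of $\Gamma$ lies in only one of them, and choose local lifts $v_i^\alpha$ of the $v_i$.
The element $\omega(v_1, v_2) \in R^{(1)}$ has degree $-2m$, so it is zero.
Hence $\omega(v_1^\alpha, v_2^\alpha) = \eps^2 W^\alpha$ for certain local functions $W^\alpha$ on $C$.
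By~\eqref{taylor} and~\eqref{local v}, their values on $\Gamma$ are
\begin{equation} \label{W}
W|_\Gamma = m (\varphi_1 \dot x_2 - \varphi_2 \dot x_1) = m \big( \kappa \dot c + H^2 \{x_1, x_2\} \big),
\end{equation}
independently of $R^{(2)}$ and of the lifts.
By~(C), the average of these values is $h$.

Adding $\eps s_i E$ to $v_i$, with $s_i \in R_{d-1}$, changes $W|_\Gamma$ by $m (s_1 \dot x_2 - s_2 \dot x_1)$.
By~(B), we can do this so that $W|_\Gamma = h$.
We keep the notation $v_i$ for the new derivations.
With $b_i' = \frac md b_i + s_i$ and $c' = x_2 b_1' - x_1 b_2'$, we now have
\begin{equation} \label{relation}
\wt x_2 v_1 - \wt x_1 v_2 = \eps c' E, \qquad \sum_\Gamma \dot c' = \frac md I_1.
\end{equation}

Adding $\eps^2 \tau_i$ to $v_i^\alpha$ changes $W^\alpha$ by $x_1 \lambda(\tau_2) - x_2 \lambda(\tau_1)$, which can be any local function vanishing on $\Gamma$.
So we may assume that $W^\alpha = h$ for all $\alpha$.
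The obstruction cocycles $o_i = (v_i^\beta - v_i^\alpha)/\eps^2$ then satisfy $x_1 \lambda(o_2) = x_2 \lambda(o_1)$.
As the overlaps avoid $\Gamma$, there are cocycles $H'$ and $\psi$, with values in $L^{-2}$ and $L^a$ respectively, such that
\[ \lambda(o_i) = x_i H', \qquad x_2 o_1 - x_1 o_2 = \psi E. \]

\begin{clm} \label{psi}
We have $\int \psi = 0$.
\end{clm}

\begin{proof}
Lift the $\wt x_i$ to $R^{(2)}$ and write $\wt x_2 v_1^\alpha - \wt x_1 v_2^\alpha = \eps v_3^\alpha$.
The $v_3^\alpha$ are local vector fields on the first-order deformation.
They reduce to $c'E$ and satisfy
\[ v_3^\beta - v_3^\alpha = \eps \psi E, \qquad \omega(v_1, v_3^\alpha) = -\eps h x_1. \]
Since $c'$ vanishes on $\Gamma$, we can write $c' = g_1^\alpha x_1 + g_2^\alpha x_2$ locally.
Choose first-order lifts $\wt g_i^\alpha$.
Then
\[ v_3^\alpha = \wt g_1^\alpha v_1 + \wt g_2^\alpha v_2 - \eps h \tau^\alpha, \qquad \text{with } \lambda(\tau^\alpha) = 1. \]
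On the overlaps, $\wt g^\beta - \wt g^\alpha = \wt e \cdot (\wt x_2, -\wt x_1) + \eps (r_1, r_2)$, where $\wt e$ lifts a cocycle $e$.
By~\eqref{relation} and~\eqref{chern},
\[ \psi = e c' + (r_1 x_1 + r_2 x_2) - h \psi_0. \]
The middle term is a coboundary, because it compares the local lifts $\wt g_1^\alpha \wt x_1 + \wt g_2^\alpha \wt x_2$ of $c'$, and $c'$ lifts globally.

For the first term, define meromorphic sections $\mu^\alpha$ by
\[ (g_1^\alpha + b_2', \; g_2^\alpha - b_1') = \mu^\alpha \cdot (x_2, -x_1). \]
Then $e = \mu^\beta - \mu^\alpha$.
The $\mu^\alpha$ are regular away from $\Gamma$ and have leading term $\frac md z^{-2}$ at $\Gamma$.
Therefore
\[ \int \psi = \frac md \sum_\Gamma \dot c' - h \deg L = \frac{m^2}{d^2} I_1 - h \deg L = 0. \qedhere \]
\end{proof}

Writing locally $o_i = \psi_i E + x_i H' \tau$ with $\lambda(\tau) = 1$, we find
\[ o_1(x_2) - o_2(x_1) = \psi + H' \{x_1, x_2\}. \]
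The left-hand side is a coboundary, since the classes of the $o_i$ lie in $\TT$.
So Claim~\ref{psi} gives $\int H' \{x_1, x_2\} = 0$.
As $x_1$ and $x_2$ span $R_1$, Lemma~\ref{T1} provides $\eta \in \TT_{2m}$ with $\lambda(\eta) = H'$, and it shows that $o_i = x_i \eta$ in $\TT$.
By Lemma~\ref{obs}(1), we can change $R^{(2)}$ so that both $v_i$ lift.
For such lifts, $\omega(v_1, v_2)$ is $\eps^2$ times a constant.
Evaluating on $\Gamma$ shows that the constant is $h$.

\subsection*{Step 3: Higher orders}

Suppose that $R^{(n)}$, $v_1$ and $v_2$ have been constructed for some $n \ge 2$.
Choose an extension $R^{(n+1)}$, and put $o_i = o(v_i)$ and $j = (n+1)m - a$.
Note that $j \ge 0$, as $m \ge 2$.
The function $\omega(v_1, v_2)$ lifts to $R^{(n+1)}$.
Comparing a global lift with the local lifts $\omega(v_1^\alpha, v_2^\alpha)$ gives
\begin{equation} \label{cycle}
x_2 \lambda(o_1) - x_1 \lambda(o_2) = 0 \quad \text{in } \HH^1(C, L^{j+2}).
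\end{equation}
Consider the Koszul sequence
\[ 0 \longrightarrow L^j(\Gamma) \xrightarrow{(x_1, x_2)} L^{j+1} \oplus L^{j+1} \xrightarrow{(x_2, -x_1)} L^{j+2}(-\Gamma) \longrightarrow 0. \]
By~\eqref{cycle}, the image of $(\lambda(o_1), \lambda(o_2))$ in $\HH^1(C, L^{j+2}(-\Gamma))$ is the coboundary of a section of $L^{j+2}|_\Gamma$.
For $s_i \in R_{nm+1}$, the image of $(s_1 H, s_2 H)$ is the coboundary of $s_1 \dot x_2 - s_2 \dot x_1$.
By~(B) and Lemma~\ref{obs}(2), we can therefore add terms $\eps^n s_i E$ to the $v_i$ so that $(\lambda(o_1), \lambda(o_2))$ has image zero.
This does not affect $\omega(v_1, v_2)$ modulo $\eps^{n+1}$.

The pair $(\lambda(o_1), \lambda(o_2))$ now comes from $\HH^1(C, L^j(\Gamma))$, which is a quotient of $\HH^1(C, L^j) \cong \TT_{j+a}$.
So $o_i = x_i \eta$ for some $\eta \in \TT_{(n+1)m}$.
After changing $R^{(n+1)}$, both $v_i$ lift.
Theorem~\ref{criterion} follows by induction. \qed

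\begin{rem}
For $d = 3$, the equations $W|_\Gamma = h$ and $m^2 I_1 = d^2 h \deg L$ have the same form as the two normalizations imposed in~\cite[\S 2]{OAI26}.
Conditions (A) and (B) are what allows us to remain within flat deformations.
\end{rem}

\section{A Pfaffian cone}

Let $S = \C[u_1, u_2, u_3]$, graded by $\deg u_1 = \deg u_2 = 2$ and $\deg u_3 = 3$.
Let $x_1, x_2$ be two further variables of degree one.

\begin{prp}[Existence of the cone] \label{cone}
There is a homogeneous skew-symmetric $7 \times 7$ matrix $M$ over $S[x_1, x_2]$, with entries of degrees between $2$ and $7$, such that $R = S[x_1, x_2]/\Pf(M)$ satisfies all assumptions of Theorem~\ref{criterion}, with $d = 12$, $|\Gamma| = 9$ and $\deg L = 100$.
\end{prp}

In this section, $\dd$ differentiates only the variables $u_i$.
Put $\dd u = \dd u_1 \wedge \dd u_2 \wedge \dd u_3$.
Let $e$ be the Euler field of $S$, let $\Omega = \iota_e \dd u$, and let $J(f,g,g')$ denote the Jacobian determinant with respect to $u$.
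For pairs $A = (A_1, A_2)$ and $B = (B_1, B_2)$ we write $[A,B] = A_1 B_2 - A_2 B_1$, using the wedge product if the entries are forms.

\subsection*{Step 1: Nine points}

The space $S_6$ has the basis $u_1^3$, $u_2^3$, $u_3^2$, $u_1^2 u_2$, $u_1 u_2^2$.
Choose three general pairs $P, Q, T \in S_6^{\oplus 2}$.
Their six entries span $S_6$.
Let $y = (y_1, y_2)$ be coordinates on $\PP^1$, and put $P^\flat = [y,P]$, $Q^\flat = [y,Q]$ and $T^\flat = [y,T]$.
These are general members of a free linear system on $\PP(2,2,3) \times \PP^1$.
Hence
\[ \Gamma = \{ P^\flat = Q^\flat = T^\flat = 0 \} \]
is a transversal intersection, contained in $\{u_1 u_2 u_3 \ne 0\}$, and it consists of $3 \cdot 6^2/12 = 9$ points.
It projects isomorphically onto the subscheme of $\PP(2,2,3)$ defined by
\[ I_\Gamma = \big( [P,Q], [Q,T], [T,P] \big). \]
This ideal is Cohen--Macaulay by the Hilbert--Burch theorem, and so it is radical.

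Fix a representative $(u,y)$ of each point of $\Gamma$.
At it, we have
\[ P = p y, \qquad Q = q y, \qquad T = t y \]
for certain numbers $p, q, t$.
These are nonzero, because for instance $P$ has only finitely many zeros in $\PP(2,2,3)$, and $[Q,T]$ does not vanish there by generality.
Let $V_{j,k} \subset \C^\Gamma$ be the space of functions obtained by evaluating forms of bidegree $(j,k)$ in $(u,y)$ at the representatives.

By Euler's formula, $\dd P^\flat$, $\dd Q^\flat$ and $\dd T^\flat$ annihilate $e$ at each point of $\Gamma$.
Thus $J(P^\flat, Q^\flat, T^\flat) = 0$ there, and we can define $j_P, j_Q, j_T \in \C^\Gamma$ by
\[ J(P_i, Q^\flat, T^\flat) = j_P y_i, \quad J(Q_i, T^\flat, P^\flat) = j_Q y_i, \quad J(T_i, P^\flat, Q^\flat) = j_T y_i \qquad (i = 1, 2). \]
Contraction with $e$ gives
\begin{equation} \label{jP}
6p \, \dd Q^\flat \wedge \dd T^\flat = j_P \, \Omega,
\end{equation}
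and cyclically.
Put $\Delta = j_P + j_Q + j_T$.

All constructions in this section are equivariant for $\mathrm{SL}_2$ acting on all pairs simultaneously.
When computing at a single point of $\Gamma$, we may therefore assume $y = (1,0)$.
Then $P^\flat = P_2$, and similarly for $Q$ and $T$.

\begin{lem}[Residues on $\Gamma$] \label{residues}
The function $\Delta$ has no zeros.
We have $V_{j,1} = \C^\Gamma$ for $j \ge 12$, and $V_{11,1} = \{ f \mid \sum_\Gamma f/\Delta = 0 \}$.
Furthermore, $j_P - j_Q \in V_{11,1}$ and
\[ \sum_\Gamma j_P/\Delta = \sum_\Gamma j_Q/\Delta = \sum_\Gamma j_T/\Delta = 3. \]
\end{lem}

\begin{proof}
By~\eqref{jP}, the wedge product of the total differentials of $P^\flat$, $Q^\flat$, $T^\flat$ at a point of $\Gamma$ is $-\frac16 \Delta \, \Omega \wedge \Omega_y$, where $\Omega_y$ is the standard twisted $1$-form on $\PP^1$.
So $\Delta \ne 0$ by transversality.
If $f$ has bidegree $(11,1)$, then $f \, \Omega \wedge \Omega_y / P^\flat Q^\flat T^\flat$ is a rational $3$-form.
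The global residue theorem~\cite[Ch.~5, \S 1]{GH78} gives $\sum f/\Delta = 0$.
(To work on a manifold, pull back along the quotient map $\PP^2 \to \PP(2,2,3)$, which is unramified over $\Gamma$.)

Now twist the Koszul resolution of $\Gamma$ by $(j,1)$.
The sheaf $\sO(j-6, 0)$ has no $\HH^1$, and $\sO(j-12, -1)$ has no cohomology at all.
Hence $\C^\Gamma / V_{j,1}$ embeds into $\HH^3(\sO(j-18, -2)) \cong S_{11-j}^*$.
This proves the claims about $V_{j,1}$.

Finally, $(j_P - j_Q) \, \dd u = [\dd P, \dd Q] \wedge \dd T^\flat$ on $\Gamma$, as one sees by taking $y = (1,0)$.
So $j_P - j_Q \in V_{11,1}$, and cyclically.
The three sums are thus equal, and they add up to $9$.
\end{proof}

At each point of $\Gamma$ define a tangent vector $\nu$ of $\C^3$ by
\[ \nu(f) = -J(f, T_1, T_2)/6t. \]
Then $\nu(T_1) = \nu(T_2) = 0$ and $\iota_\nu \Omega = \dd T^\flat$.
If $\gamma$ is a covector with $\gamma(e) = 0$, then $\Omega \wedge \gamma = 0$, and contracting with $\nu$ gives
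\begin{equation} \label{nu}
\gamma(\nu) \, \Omega = \gamma \wedge \dd T^\flat.
\end{equation}
In particular, by~\eqref{jP},
\begin{equation} \label{nu j}
6p \, \nu(Q^\flat) = j_P, \qquad 6q \, \nu(P^\flat) = -j_Q.
\end{equation}

\begin{lem}[Correction terms] \label{chi}
There are forms $\chi_1, \chi_2, \chi_3$ of bidegree $(5,2)$ such that at every point of $\Gamma$, the vector
\[ \big( \nu(P^\flat) + \chi_1, \; -\nu(Q^\flat) + \chi_2, \; \chi_3 \big) \]
is a multiple of $(p,q,t)$.
\end{lem}

\begin{proof}
We first show that every relation $\sum_{i=1}^6 f_i g_i = 0$, where $f_i \in S_{11}$ and the $g_i$ span $S_6$, is a combination of Koszul relations.
After a linear change, we may assume
\[ (g_1, \dots, g_6) = (u_1^3, u_2^3, u_3^2, u_1^2 u_2, u_1 u_2^2, 0). \]
In $S/(g_1, g_2, g_3)$, the part of degree $11$ is spanned by $u_2 u_3 g_4 = u_1 u_3 g_5$, while $u_1 u_3 g_4 = u_2 u_3 g_5 = 0$.
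So the Koszul relations among $g_4, g_5, g_6$ allow us to move $f_4, f_5, f_6$ into $(g_1, g_2, g_3)$.
Further Koszul relations make them zero.
What remains is a relation on a regular sequence, which proves the assertion.

By~\eqref{nu j}, the cross product of $(\nu(P^\flat), -\nu(Q^\flat), 0)$ with $(p,q,t)$ is
\[ \psi = \tfrac16 \big( J(Q^\flat, T_1, T_2), \; J(P^\flat, T_1, T_2), \; j_P - j_Q \big). \]
By Lemma~\ref{residues}, its entries are represented by forms $\psi_k(u,y)$ of bidegree $(11,1)$.
Since $\psi$ is orthogonal to $(p,q,t)$, we get
\[ \psi_1(u,P) + \psi_2(u,Q) + \psi_3(u,T) \in I_\Gamma. \]
Adding multiples of $P^\flat$, $Q^\flat$, $T^\flat$ to the $\psi_k$, we can make this expression zero.
It is then a relation on the six entries of $P, Q, T$ with coefficients in $S_{11}$, and hence a combination of Koszul relations with coefficients in $S_5$.

The Koszul relation between $P_i$ and $Q_k$ contributes $y_i y_k (q, -p, 0)$ to $\psi$, and similarly for the other choices of two pairs.
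The one between $P_1$ and $P_2$ contributes zero, and likewise for $Q$ and $T$.
It follows that $\psi = -\chi \times (p,q,t)$ for some $\chi \in V_{5,2}^{\oplus 3}$, as required.
\end{proof}

\subsection*{Step 2: The matrix}

We write $M$ as a $2$-form in the seven symbols
\[ \dd u_1, \ \dd u_2, \ \dd u_3, \ \pi, \ \rho, \ \zeta_1, \ \zeta_2, \qquad \text{of degrees } 2, 2, 3, 0, 0, 1, 1. \]
Let $\chi_k(x, \zeta)$ denote the polarization of the quadratic form $\chi_k$ in $y$, evaluated at the pairs $x$ and $\zeta$.
Fix a number $\sigma \ne 0$, to be specified at the end, and set
\begin{align*}
\theta_i &= \dd T_i + P_i \pi + Q_i \rho \qquad (i = 1, 2), \\
N &= (1 + \sigma) \, \pi \wedge [\dd P, x] + (1 - \sigma) \, \rho \wedge [\dd Q, x], \\
K &= \pi \wedge \chi_1(x, \zeta) + \rho \wedge \chi_2(x, \zeta) + \tfrac65 \, \dd \chi_3(x, \zeta), \\
M &= \Omega + [\theta, \zeta] + N + \sigma K + M'.
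\end{align*}
Here $M'$ is a general $2$-form of degree $7$ with coefficients in $(x_1, x_2)^2$.
The form $M$ is homogeneous of degree $7$, and its entries have degrees between $2$ and $7$.
Let $R = S[x_1, x_2]/\Pf(M)$ and $X_0 = \Spec R$.

\begin{lem}[Geometry of $X_0$] \label{X0}
Away from the origin, $X_0$ is a smooth surface.
It meets $\{x = 0\}$ in the cone over $\Gamma$.
For each representative $(u,y)$, the tangent plane of $X_0$ at the point $(u,0)$ is spanned by $e$ and
\[ \delta = (\nu + y_1 \partial_{x_1} + y_2 \partial_{x_2})/\Delta. \]
\end{lem}

\begin{proof}
At a point with $x \ne 0$, the value of $M'$ can be any $2$-form.
By generic smoothness, $X_0 \cap \{x \ne 0\}$ is smooth of codimension three.

Now let $x = 0$ and $u \ne 0$.
Then $M^3$ is a nonzero constant times $\Omega \wedge \theta_1 \wedge \theta_2 \wedge \zeta_1 \wedge \zeta_2$.
It vanishes exactly when $\theta_1$ and $\theta_2$ are dependent on the space $\Pi = \langle e, \partial_\pi, \partial_\rho \rangle$.
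If $e^*, \pi, \rho$ is the dual basis of $\Pi^*$, then $\theta_i|_\Pi = 6 T_i e^* + P_i \pi + Q_i \rho$.
So we obtain the zero set of $I_\Gamma$.

Consider a point of $\Gamma$, with $y = (1,0)$.
There, $M = \Omega + \theta_1 \wedge \zeta_2 - \dd T_2 \wedge \zeta_1$ has rank four.
Its kernel is spanned by
\[ \Pi_0 = \Pi \cap \ker \theta_1 \quad \text{and} \quad v_0 = \partial_{\zeta_1} - \nu. \]
Let $D$ be the derivative of $M$ in a direction $(u', x_1', x_2')$.
This direction is tangent to $X_0$ if and only if $D$ restricts to zero on the kernel.

Only $N$ contributes to $D|_\Pi$.
On $\Pi$ we get
\begin{align*}
D &= 6 x_2' \big( (1 + \sigma) p \, \pi + (1 - \sigma) q \, \rho \big) \wedge e^*, \\
D \wedge \theta_1 &= -12 \sigma p q \, x_2' \; \pi \wedge \rho \wedge e^*.
\end{align*}
So $D|_{\Pi_0} = 0$ if and only if $x_2' = 0$.
Assume this, and let $e'$ be the derivative of $e$ in the direction $u'$.
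The contributions to $(\iota_{v_0} D)|_\Pi$ are as follows:
\begin{align*}
\Omega &: \quad \dd T_2(e') \, e^*, \\
[\theta, \zeta] &: \quad \big( 6 \, \dd T_2(u') - \dd T_2(e') \big) e^* + \dd P_2(u') \, \pi + \dd Q_2(u') \, \rho, \\
N &: \quad -x_1' \big( (1 + \sigma) \nu(P_2) \, \pi + (1 - \sigma) \nu(Q_2) \, \rho \big), \\
\sigma K &: \quad -\sigma x_1' \big( \chi_1 \pi + \chi_2 \rho + 6 \chi_3 e^* \big).
\end{align*}
In the second line we differentiated Euler's formula $\dd T_2(e) = 6 T_2$.
The sum vanishes on $\Pi_0$ if and only if
\[ (\dd P_2, \dd Q_2, \dd T_2)(u' - x_1' \nu) - \sigma x_1' \big( \nu(P_2) + \chi_1, \, -\nu(Q_2) + \chi_2, \, \chi_3 \big) \]
is a multiple of $(p,q,t)$.
By Lemma~\ref{chi}, the second term can be dropped.
By the transversality of the three divisors defining $\Gamma$, the condition then says that $u' - x_1' \nu \in \C e$.
So the tangent space is as stated.
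Since $X_0$ has dimension at least two at each of its points, it is smooth here.
\end{proof}

By Fact~\ref{BE} and Lemma~\ref{X0}, the ring $R$ is a normal Gorenstein domain of dimension two, and its graded deformations are unobstructed.
The group $\C^*$ acts freely on $X_0 \setminus \{0\}$, since at each point either $x \ne 0$ or $u_1 u_3 \ne 0$.
So $R$ is the section ring of an ample line bundle $L$ on a smooth curve $C$.
The space $R_1$ has the basis $x_1, x_2$, whose base scheme is the reduced scheme $\Gamma$.

The Pfaffians have degrees $(d_i) = (12, 12, 13, 13, 14, 14, 15)$, and the last module in the resolution is generated in degree $31$.
As the weights of the five variables have sum $9$ and product $12$, we find $a = 31 - 9 = 22$ and
\[ \deg L = \frac{1}{6 \cdot 12} \Big( \sum d_i^3 - \sum (31 - d_i)^3 + 31^3 \Big) = \frac{16713 - 39304 + 29791}{72} = 100. \]
Thus $d = 12$ and $m = 10$.

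\subsection*{Step 3: Conditions (A) and (B)}

We trivialize $L|_\Gamma$ by means of the chosen representatives.
Let $H$ be the principal part of degree $-12$ for which $\dot f = \delta f$ whenever $f$ vanishes on $\Gamma$.
Then $\dot x_i = y_i/\Delta$, so (B) is a restatement of Lemma~\ref{residues}.

By~\eqref{bracket}, the residue of $H \{g,g'\} \lambda$ at a point of $\Gamma$ is $(Eg) \, \delta g' - (Eg') \, \delta g$.
To prove (A), it suffices to show that this function lies in $\Delta^{-1} V_{11,1}$ for monomials $g, g'$ of total degree $12$.
This is clear if $g$ or $g'$ is divisible by some $x_i$.
If $g, g' \in S$, apply~\eqref{nu} to $\gamma = \iota_e(\dd g \wedge \dd g')$.
It shows that the function equals $J(g, g', T^\flat)/\Delta$, and the numerator has bidegree $(11,1)$.

\subsection*{Step 4: Condition (C)}

Sort the terms of $M$ by their degree in $\zeta$.
The part not involving $\zeta$ is $\Omega + N + N'$, where $N'$ has coefficients in $(x_1, x_2)^2$.
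The part linear in $\zeta$ is $[\theta + \theta', \zeta]$, where $\theta'$ has coefficients in $(x_1, x_2)$.
So $\Pf(M)$ contains the two polynomials $F_1, F_2$ defined by
\[ \tfrac12 (\theta_i + \theta_i') \wedge (\Omega + N + N')^2 = F_i \; \pi \wedge \rho \wedge \dd u. \]
We expand them in powers of $x$.
We have $\Omega^2 = 0$ and
\[ \Omega \wedge N = 6 \big( (1 + \sigma) [P,x] \, \pi + (1 - \sigma) [Q,x] \, \rho \big) \wedge \dd u. \]
Hence $F_i$ has no term of order zero in $x$, and its linear term is $[x, G_i]$, where $G_i = (G_{i1}, G_{i2})$ is the pair
\[ G_i = 6 (1 + \sigma) \, Q_i P - 6 (1 - \sigma) \, P_i Q. \]

\begin{clm} \label{quadratic}
Let $F_i^{(2)}$ be the part of $F_i$ that is quadratic in $x$.
There is an $f \in V_{11,1}$ such that on $\Gamma$,
\[ F_i^{(2)}(u,y) = \big( f - (1 - \sigma^2) j_T \big) y_i \qquad (i = 1, 2). \]
\end{clm}

\begin{proof}
There are three contributions.
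The first is $\theta_i' \wedge \Omega \wedge N$, which vanishes at $(u,y)$ because $[P,y] = [Q,y] = 0$.
The second is $\theta_i \wedge \Omega \wedge N'$.
It gives $g_1 P_i + g_2 Q_i + g_3 T_i$, where the $g_k$ have bidegree $(5,2)$ and do not depend on $i$.
Its value is $f y_i$, with $f = g_1 p + g_2 q + g_3 t \in V_{11,1}$.
The third is $\frac12 \theta_i \wedge N^2$.
It gives $-(1 - \sigma^2) J(T_i, [P,x], [Q,x])$, whose value is $-(1 - \sigma^2) j_T y_i$.
\end{proof}

Write $F_i = [x, \wt G_i]$, where $\wt G_i \equiv G_i$ modulo $(x_1, x_2)$.
On $C$ we then have $\wt G_i = b_i^\circ \cdot (x_1, x_2)$ for sections $b_i^\circ \in \HH^0(C, L^{11}(\Gamma))$.
At a point of $\Gamma$, the value of $G_i$ is $12 \sigma p q \, y_i \cdot y$.
Consequently $\Res(b_i^\circ \lambda) = k \dot x_i$ for a nowhere vanishing function $k \in \C^\Gamma$ that does not depend on $i$.
The residue theorem on $C$ gives $\sum_\Gamma k g \dot x_i = 0$ for all $g \in R_{11}$.
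By~(B), $k$ is constant.
So we may take $b_i = b_i^\circ/k$.

We can now compute $I_1$.
Modulo $(x_1, x_2)$, we have
\[ k c = \wt G_{12} - \wt G_{21} \equiv -12 [P,Q]. \]
Elements of $(x_1, x_2)$ do not contribute to $I_1$, by~(B).
Also, $\delta [P,Q] = (j_P + j_Q)/6\Delta$ by~\eqref{nu j}.
So Lemma~\ref{residues} yields
\[ k I_1 = -12. \]

For $I_2$, consider a point of $\Gamma$ with $y = (1,0)$.
By~\eqref{taylor}, the value of $H^2 \{x_1, x_2\}$ there is $x_1 b_1 \cdot \delta(x_2/x_1)$.
We have $k x_1 b_1 = \wt G_{11}$ and $x_2/x_1 = \wt G_{12}/\wt G_{11}$, and $\wt G_{12}$ vanishes at the point.
Using~\eqref{nu j} and Claim~\ref{quadratic}, we get
\begin{align*}
k H^2 \{x_1, x_2\} = \delta \wt G_{12} &= \big( \nu(G_{12}) + F_1^{(2)}(u,y) \big)/\Delta \\
&= \big( f - (1 + \sigma) j_Q - (1 - \sigma) j_P - (1 - \sigma^2) j_T \big)/\Delta.
\end{align*}
Summing over $\Gamma$ gives $k I_2 = 3 \sigma^2 - 9$.
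Thus $I_1 \ne 0$ and $I_2/I_1 = (3 - \sigma^2)/4$.
Condition~(C) requires this ratio to be
\[ \frac{10 \cdot 9}{144 \cdot 100} - \frac{21}{12} = -\frac{279}{160}. \]
This is achieved by $\sigma^2 = 399/40$, and Proposition~\ref{cone} is proved. \qed

\section{Proof of Theorem~\ref{main}} \label{proof main}

Let $M$ and $R$ be as in Proposition~\ref{cone}.
Choose $n \ge 2$ such that $\TT_j = 0$ for $j > 10n$, and let $R^{(n)}$, $v_1$, $v_2$ be given by Theorem~\ref{criterion}.
Applying Fact~\ref{BE} at each order, we see that $R^{(n)}$ is defined by the Pfaffians of a homogeneous matrix $M + \eps M_1 + \dots + \eps^n M_n$.

\subsection*{Step 1: The surface}

Fix an integer $\ell > 10n + 7$.
Let $M_\infty$ be a general skew-symmetric matrix of forms of \emph{ordinary} degree $\ell$ in the five variables $u, x$.
Put
\[ \wt M = M + M_1 + \dots + M_n + M_\infty. \]
Let $X \subset \C^5$ be defined by $\Pf(\wt M)$.
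Let $\overline X \subset \PP^5$ be the Pfaffian scheme obtained by homogenizing all entries of $\wt M$ to ordinary degree $\ell$.

The only base point in $\PP^5$ of the forms of degree $\ell$ in $u, x$ is the origin $0 \in \C^5$.
By generic smoothness, $\overline X \setminus \{0\}$ is smooth of codimension three.
All entries of $\wt M$ vanish at $0$.
So $0 \in X$, and the Zariski tangent space at this point has dimension five.
By Fact~\ref{BE}, $\overline X$ is an arithmetically Gorenstein surface.
It is therefore connected and normal, and $0$ is its only singular point.

\subsection*{Step 2: The tangent sheaf}

We return to the weighted grading.
Write $\wt M = \sum_{k \ge 0} \wt M_k$, where the degree of each entry of $\wt M_k$ exceeds that of the corresponding entry of $M$ by $k$.
Let $s$ be a parameter of degree $-1$.
The matrix $\sum s^k \wt M_k$ defines graded deformations of $R$ to all orders in $s$.
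Modulo $s^{10n+1}$, we recover $R^{(n)}$ with $\eps = s^{10}$, so $v_1$ and $v_2$ are defined to this order.
By Lemma~\ref{obs}, all further obstructions to lifting them lie in spaces $\TT_j$ with $j > 10n$.
Hence they lift to all orders.

By homogeneity, the coefficients of high powers of $s$ have high degree in $u, x$.
We may therefore set $s = 1$, and we obtain derivations $v_1, v_2$ of
\[ \widehat\sO_{X,0} = \C[[u,x]]/\Pf(\wt M). \]
For any two of the five coordinates, say $g$ and $g'$, the congruence $\omega(v_1, v_2) \equiv h \eps^2$ becomes
\begin{equation} \label{det}
v_1(g) v_2(g') - v_2(g) v_1(g') = h \{g,g'\} + (\text{terms of higher degree}).
\end{equation}
Here $\{g,g'\}$ stands for a homogeneous polynomial representing the bracket in $R$.
Since $X_0 \setminus \{0\}$ is smooth, these brackets and $\Pf(M)$ have no common zero except the origin.
So they generate an ideal of finite colength.
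This property persists when terms of higher degree are added to the generators.
Hence the determinants~\eqref{det} generate an ideal of finite colength in $\widehat\sO_{X,0}$.

It follows that the map
\[ (v_1, v_2) \colon \widehat\sO_{X,0}^{\oplus 2} \longrightarrow \sT_{X,0} \otimes \widehat\sO_{X,0} \]
is an isomorphism on the punctured spectrum.
Both modules are reflexive and the ring is normal, so the map is an isomorphism.
By faithful flatness, $\sT_{X,0}$ is free. \qed

\section{Proof of Corollaries~\ref{codim} and~\ref{smoothable}}

\subsection*{Proof of Corollary~\ref{codim}}

For $X$ as in Section~\ref{proof main} and any $k \ge 0$, the variety $X \times \C^k \subset \C^{5+k}$ is a counterexample of codimension three.

The converse is a combination of known results.
Let $Y$ have codimension at most two in a smooth variety, and assume that $\sT_Y$ is locally free.
Then $Y$ is normal~\cite[Thm.~3]{Lip65} and its canonical sheaf is invertible.
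So its local rings of dimension at most two are Gorenstein.
A Gorenstein ideal of height at most two in a regular local ring is a complete intersection~\cite[Cor.~21.20]{Eis95}.
Hence $Y$ is a local complete intersection outside a closed set of codimension at least three.
It is smooth there by~\cite[Cor.~1.3]{Kal11}, and then smooth everywhere by~\cite[Corollary]{Fle88}.

Finally, a counterexample is normal, so it has dimension at least two.
By the above, its embedding dimension is then at least five. \qed

\subsection*{Proof of Corollary~\ref{smoothable}}

Take the surface $\overline X$ of Section~\ref{proof main}.
Only the smoothing remains to be found.
Join the matrix defining $\overline X$ by a line to a general skew-symmetric matrix of forms of degree $\ell$ on $\PP^5$.
By Fact~\ref{BE}, the Pfaffian schemes form a flat family over the open part of the line where they have codimension three.
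The general member of this family is a smooth surface. \qed

\end{document}
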